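\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[parfill]{parskip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\KK{\mathbb K}
\newcommand\Sph{\widehat{\mathbb C}}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
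\newcommand\cZ{\mathcal Z}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Wh}{Wh}

\title{A rigidity theorem for homology cobordisms\\ of closed hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed oriented hyperbolic $3$-manifold whose fundamental group embeds in a right-angled Artin group. By the work of Agol and Wise, every closed hyperbolic $3$-manifold has a finite cover of this kind. We prove that $M$ is the only manifold in its homology cobordism class with a residually torsion-free nilpotent fundamental group, even when topological and rational homology cobordisms are allowed. Moreover, $M$ minimizes the Thurston norm in this class, and its group embeds in a quotient of the group of any other member. The proof starts from the Lagrangian relation which underlies the ``Magnus functor'', taken here with $\ell^2$-coefficients in an infinite cyclic cover of a $4$-manifold. We use this Lagrangian as a boundary condition in the Dirichlet principle. This produces a Kleinian group, which we identify by means of Teichm\"uller's uniqueness theorem.
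\end{abstract}

\section{Introduction}

Let $M$ and $M'$ be closed connected oriented $3$-manifolds. A \emph{homology cobordism} from $M$ to $M'$ is a compact oriented $4$-manifold $W$ with $\partial W=(-M)\sqcup M'$ such that the inclusions of $M$ and $M'$ induce isomorphisms in homology. A basic question is how much of the topology of $M$ is remembered by its homology cobordism class.

The classical results suggest that very little is. Every class contains infinitely many hyperbolic manifolds, by the constructions of Myers \cite{My83} and Ruberman \cite{Ru90}. In the topological category, all homology spheres belong to a single class, by Freedman \cite{Fr82}. What does survive is the nilpotent part of the fundamental group, as shown by Stallings \cite{St65}, together with signatures and Witt classes attached to solvable covers \cite{COT03,Ha08,CO13}. These invariants separate many classes. For instance, Cochran and Tanner \cite{CT14} used Massey products to exhibit classes with no Seifert fibered member. But they have not been expected to determine a hyperbolic manifold.

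Much more is known for \emph{ribbon} homology cobordisms, i.e.\ those without $3$-handles. There the fundamental group of one end surjects onto that of $W$, and this leads to rigidity statements. We mention the theorem of Casson and Gordon on fibered ribbon knots \cite{CG83}, the work of Daemi, Lidman, Vela-Vick and Wong \cite{DLVW22}, Agol's partial order \cite{Ag22} and the recent papers \cite{Su26,Gh26}. No such surjection is available for a general homology cobordism.

For manifolds with boundary, the Magnus and Gassner representations are invariants of homology cobordism. Florens, Massuyeau and Serrano de Rodrigo \cite{FMS16} extended the Magnus representation to a functor on the category $\mathsf{Cob}_G$ of $3$-dimensional cobordisms with a representation in an abelian group $G$. It assigns to a cobordism the Lagrangian formed by the twisted homology classes of the boundary that die, up to torsion, in the interior. They showed that it descends to the quotient of $\mathsf{Cob}_G$ by the relation of $4$-dimensional homology cobordism. Their functor is trivial on closed manifolds, which are the endomorphisms of the unit object. In this paper, we apply the same Lagrangian construction, with non-commutative coefficients, to an infinite cyclic cover of the $4$-manifold itself. We deduce that, on a large class of closed manifolds, homology cobordism coincides with homeomorphism.

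Let us call a $3$-manifold \emph{special} if its fundamental group embeds in a right-angled Artin group. Such a group is residually torsion-free nilpotent \cite{DK92}. Our first result can be regarded as a Mostow rigidity theorem for homology cobordisms.

\textbf{Theorem I.}
\emph{Let $M$ be a special closed hyperbolic $3$-manifold, and let $M'$ be a closed $3$-manifold whose fundamental group is residually torsion-free nilpotent. For any topological rational homology cobordism $W$ from $M$ to $M'$, there is an orientation-preserving homeomorphism $M\to M'$ which induces the same isomorphism in rational homology as $W$.}

Every closed hyperbolic $3$-manifold is virtually special \cite{HW08,Ag13,Wi21}, and finite covers of special manifolds are special. Thus \emph{every closed hyperbolic $3$-manifold has a finite cover $N$ such that two finite covers of $N$ are homology cobordant only if they are isometric}. The case $M'=M$ shows that a homology cobordism from $M$ to itself acts on $H_1(M;\QQ)$ as an isometry does, and in particular with finite order. To our knowledge, these statements are new even for smooth integral homology cobordisms.

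Some hypothesis on $M'$ is needed, in view of \cite{My83,Ru90}. With no hypothesis at all, $M$ is still the simplest member of its class in the following sense.

\textbf{Theorem II.}
\emph{Let $W$ be a topological rational homology cobordism from a special closed hyperbolic $3$-manifold $M$ to an arbitrary closed $3$-manifold $M'$. Then $\pi_1(M)$ embeds in the largest residually torsion-free nilpotent quotient of $\pi_1(M')$. Moreover, the Thurston norms satisfy}
$$
x_M(\xi|_M)\ \leq\ x_{M'}(\xi|_{M'}) \qquad \hbox{\emph{for all} } \xi\in H^1(W;\RR).
$$

Both theorems come from one statement about the group $\Pi$ obtained from $\pi_1(W)$ by killing the intersection of its rational derived series: in $\Pi$, the group $\pi_1(M)$ is conjugate into the image of $\pi_1(M')$. (See Theorem~\ref{th:main}, where ``special'' is weakened to the RFR$p$ condition of Koberda and Suciu.) By comparison, Stallings' theorem only says that these two subgroups have the same closure in the pro-$p$ completion, for a suitable prime $p$.

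The proof runs as follows. Agol's fibering theorem \cite{Ag08} provides a fibered cover of $M$ which extends to a cover of $W$. We double this cover along its other end, and obtain a homology cobordism between two surface bundles. Its infinite cyclic cover satisfies the duality of a $3$-dimensional cobordism between the fibers \cite{Mi68}, so that it defines a Lagrangian $\cL$. With $\ell^2$-coefficients, $\cL$ is a space of $1$-forms on a countable union of discs, and it is the closure of the differentials of a class of functions which is stable under composition. Because of this non-linear property, the dipole potentials with boundary condition $\cL$ are univalent. They assemble the discs into Riemann spheres, on which the monodromy acts quasiconformally. We show that each sphere consists of exactly two discs, one from each end. The two ends thus have conjugate groups, and Bass--Serre theory concludes the argument.

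Several ideas are borrowed. Uniformization by dipoles is the method of Hilbert, Koebe and Courant \cite{Co50}, and Lagrangian spaces of harmonic forms were used as boundary conditions by Shiba \cite{Sh71}. Our use of Teichm\"uller's theorem is modelled on the contraction property of Thurston's skinning map (see \cite{Mc90}). To rule out degenerate Kleinian groups we use that rational operators have finite rank across a wall, in the spirit of Linnell's rationality criterion \cite{Li00}. The algebra relies on the work of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL20} on locally indicable groups. Division rings of the same kind were recently applied to concordance by Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM26}, for groups having the nilpotent quotients of a free group.

Section~\ref{sec:coefficients} sets up the coefficient systems. The Lagrangian is constructed in Section~\ref{sec:Lagrangian} and the Riemann spheres in Section~\ref{sec:uniformization}. Section~\ref{sec:fibered} treats cobordisms between surface bundles, and Theorems I and II are derived in Section~\ref{sec:proofs}. An appendix contains the proof of a lemma on division rings.

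\textbf{Conventions.}
Closed $3$-manifolds are connected and oriented, and $4$-manifolds are topological. A compact topological manifold and its boundary have the homotopy type of a finite CW-pair, and we use such a model for cellular chains. A \emph{rational} (respectively, $\ZZ/p$) \emph{homology cobordism} is defined as above with coefficients in $\QQ$ (respectively, $\ZZ/p$). Functions and differential forms are complex-valued, and $\Sph$ is the Riemann sphere. We refer to \cite{Lu02} for Hilbert modules and their von Neumann dimension.


\section{Coefficients in division rings} \label{sec:coefficients}

This section introduces the quotients of the fundamental group that serve as coefficients.

\subsection{Review of the Linnell division ring}

For a countable group $G$, let $\cN(G)$ be the von Neumann algebra generated by the left multiplications on $\ell^2(G)$, and let $\cU(G)$ be the algebra of affiliated operators. We have
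$$
\CC[G]\subset \cN(G)\subset \ell^2(G)\subset \cU(G).
$$
Let $\cD(G)$ be the division closure of $\CC[G]$ in $\cU(G)$. An inclusion of groups induces inclusions of all these objects. Recall that $G$ is \emph{locally indicable} if each of its non-trivial finitely generated subgroups surjects onto $\ZZ$. For such a group, we use the following results of \cite[Theorems 1.1 and 1.5, Section 6]{JL20}.

\begin{itemize}
\item[(D1)] $\cD(G)$ is a division ring, stable under the adjoint. The rank of a matrix over $\cD(G)$ is its von Neumann rank.
\item[(D2)] Let $\varphi\colon G\to\ZZ$ be onto with kernel $\Gamma$, and let $\varphi(t)=1$. Then $\cD(\Gamma)$ and $t^{\pm1}$ generate a skew Laurent polynomial ring $\cD(\Gamma)[t^{\pm1}]$, whose Ore division ring of fractions is $\cD(G)$.
\item[(D3)] Let $G=P/\bigcap_k N_k$, where $P$ is finitely generated and $(N_k)$ is a descending chain of normal subgroups. The von Neumann rank over $P/N_k$ of a matrix over $\CC[P]$ converges to its von Neumann rank over $G$.
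\end{itemize}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma} \label{lem:descent}
For any subgroup $S$ of a countable locally indicable group $G$, we have $\cD(G)\cap\cU(S)=\cD(S)$.
\end{lemma}

\subsection{Admissible quotients}

Let $V$ be a rational homology cobordism with boundary components $M_-$ and $M_+$. Consider epimorphisms
$$
\pi_1(V)\stackrel{q}{\longrightarrow}\Pi\stackrel{\varphi}{\longrightarrow}\ZZ
$$
where $\Pi$ is locally indicable. Set $\Gamma:=\ker\varphi$ and let $X$ be the infinite cyclic cover of $V$. The letter $\KK$ stands for either $\QQ$ or $\cD(\Gamma)$. In both cases $\KK[t^{\pm1}]$ is a Euclidean ring with involution, and $H_*(V;\KK[t^{\pm1}])=H_*(X;\KK)$. We say that $(q,\varphi)$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $H_*(V,M_\pm;\cD(\Pi))=0$;
\item[(A2)] for both choices of $\KK$, the lift of any loop in $\ker q$ is zero in $H_1(V;\KK[t^{\pm1}])$.
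\end{itemize}
It is enough to check (A2) on normal generators of $\ker q$. By the five-term exact sequence, (A2) implies that $H_1(X;\KK)\to H_1(\Gamma;\KK)$ is an isomorphism.

The \emph{rational derived series} of a group $P$ is defined by $P^{(0)}:=P$ and $P^{(k+1)}:=\ker\big(P^{(k)}\to H_1(P^{(k)};\QQ)\big)$. Its intersection is denoted by $P^{(\omega)}$. The groups $P/P^{(k)}$ are poly-(torsion-free abelian). Hence they are locally indicable, and so is $P/P^{(\omega)}$.

\begin{lemma} \label{lem:admissible}
Let $W$ be a rational homology cobordism, let $P:=\pi_1(W)$ and $\Pi:=P/P^{(\omega)}$. The projection $P\to\Pi$ forms an admissible pair with any epimorphism $\varphi\colon\Pi\to\ZZ$.
\end{lemma}

\begin{proof}
Set $\Pi_k:=P/P^{(k)}$ and $\Gamma_k:=\ker(\varphi\colon \Pi_k\to\ZZ)$ for $k\geq1$. A finite free chain complex over $\QQ[\Pi_k]$ which is acyclic after augmentation is acyclic over the Ore division ring of $\QQ[\Pi_k]$ \cite[Proposition 2.10]{COT03}, hence over $\cD(\Pi_k)$. So (A1) follows from (D1) and (D3).

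Let $w\in P^{(\omega)}$. Condition (A2) holds for $\KK=\QQ$ because $w\in P^{(2)}$. For $\KK=\cD(\Gamma)$, let $A$ be the matrix over $\ZZ[P]$ of the cellular boundary map in degree $2$, and let $z$ be the $1$-chain given by a lift of $w$. Since $w\in P^{(k+1)}$, the vector $z$ lies in the row space of $A$ over $\QQ[\Pi_k]$ for every $k$.

Suppose that $z$ is not in the row space of $A$ over $\cD(\Gamma)[t^{\pm1}]$. Diagonalize $A$ by invertible matrices over this ring. In the new basis, some coordinate of $z$ has a non-zero remainder modulo the corresponding diagonal entry (which may be zero). All of this is expressed by finitely many equations and inequations between elements of $\cD(\Gamma)$ and their conjugates by powers of $t$.

A division ring generated by an image of $\CC[P]$ is determined by its rank function \cite[Theorem 4.4.1]{Co95}. By (D3), $\cD(\Pi)$ therefore embeds over $\CC[P]$ in a non-principal ultraproduct of the $\cD(\Pi_k)$, and $\cD(\Gamma)$ goes into the ultraproduct of the $\cD(\Gamma_k)$. Thus our equations and inequations can be satisfied in $\cD(\Gamma_k)$ for some $k$. Then $z$ is not in the row space of $A$ over $\cD(\Gamma_k)[t^{\pm1}]$, which is a contradiction.
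\end{proof}

Keep the notation of Lemma~\ref{lem:admissible}, with $W$ going from $M$ to $M'$, and let $B\subset\Pi$ be the image of $\pi_1(M')$. The double $V:=W\cup_{M'}(-W)$ is a rational homology cobordism from $M$ to $M$. Its fundamental group surjects onto the amalgam $\Pi*_B\overline{\Pi}$, where $\overline\Pi$ is a second copy of $\Pi$. We extend $\varphi$ to the amalgam through the folding map $\Pi*_B\overline{\Pi}\to\Pi$.

\begin{lemma} \label{lem:double}
The pair formed by $\pi_1(V)\to\Pi*_B\overline{\Pi}$ and $\varphi$ is admissible.
\end{lemma}

\begin{proof}
The kernel of the folding map acts freely on the Bass--Serre tree. So it is free, and the amalgam is locally indicable. By Lemma~\ref{lem:admissible} and extension of scalars, each half of $V$ is acyclic over $\cD(\Pi*_B\overline{\Pi})$ relative to either of its ends. This gives (A1). The kernel of $\pi_1(V)\to\Pi*_B\overline{\Pi}$ is normally generated by the two copies of $P^{(\omega)}$. Each of these loops already dies in the homology of the corresponding half, which gives (A2).
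\end{proof}


\section{The Lagrangian of a fibered cobordism} \label{sec:Lagrangian}

We now associate a Lagrangian to a homology cobordism between surface bundles, first in homological terms and then as a space of differential forms.

\subsection{Fibered cobordisms} \label{subsec:setting}

A \emph{fibered cobordism} is a rational homology cobordism $V$ with $b_1(V)\geq2$, equipped with an admissible pair $(q,\varphi)$ such that:
\begin{itemize}
\item the groups $\pi_\pm:=\pi_1(M_\pm)$ inject in $\Pi$;
\item $M_\pm$ is the mapping torus of a pseudo-Anosov homeomorphism of a closed connected surface, and $\varphi|_{M_\pm}$ is $d_\pm$ times the class of the fibration, for some integer $d_\pm\geq1$.
\end{itemize}
(The $4$-manifold $V$ is not assumed to fiber.) We fix a fibered cobordism until the end of Section~\ref{sec:fibered}.

We have $\partial X=F\times\RR$ with $F=F_-\sqcup F_+$, where $F_\pm$ consists of $d_\pm$ copies of the fiber of $M_\pm$. The boundary orientation of $\partial X$ orients $F$. Each component of $F$ is given the complex structure and the holomorphic quadratic differential defined by the invariant foliations of the monodromy. Distances refer to the hyperbolic metric of this complex structure.

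Let $\Omega\to F$ be the $\Gamma$-cover induced by $q$. Its components are simply connected and we call them \emph{discs}. A disc is \emph{negative} or \emph{positive} according to whether it lies over $F_-$ or $F_+$. We can view $\Omega$ as the orbit space of the suspension flow on the boundary of the $\Pi$-cover of $V$. Hence the conformal action of $\Gamma$ on $\Omega$ extends to an action of $\Pi$ by quasiconformal homeomorphisms, which are lifts of powers of the monodromies. The $\Pi$-set of discs is $\Pi/\pi_-\sqcup\Pi/\pi_+$.

The following lemma is Milnor's duality \cite{Mi68}. It says that $X$ behaves like one of the $3$-dimensional cobordisms of \cite[Section 4]{FMS16}.

\begin{lemma} \label{lem:half}
The class $[F]$ is zero in $H_2(\Gamma;\QQ)$. For both choices of $\KK$, the rank of $H_1(F;\KK)\to H_1(\Gamma;\KK)$ is half the dimension of $H_1(F;\KK)$.
\end{lemma}

\begin{proof}
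Pull back a generator of $H^1_c(\RR)$ by an equivariant proper map $X\to\RR$. Its Poincar\'e dual in $H_3(X,\partial X)$ has boundary $\pm[F]$, which proves the first statement.

Set $\Lambda:=\KK[t^{\pm1}]$. The finitely generated $\Lambda$-modules $H_*(V,M_\pm;\Lambda)$ are torsion. For $\KK=\cD(\Gamma)$ this is (A1) together with (D2). For $\KK=\QQ$ it holds because $t-1$ acts bijectively on them, as $H_*(V,M_\pm;\QQ)=0$. So all the terms of the exact sequence
\begin{multline*}
0\to H_3(X)\to H_3(X,\partial X)\to H_2(F)\to H_2(X)\to H_2(X,\partial X)\to H_1(F)\\
\to H_1(X)\to H_1(X,\partial X)\to H_0(F)\to H_0(X)\to H_0(X,\partial X)\to 0
\end{multline*}
with coefficients in $\KK$ are finite-dimensional. Poincar\'e duality and universal coefficients identify $H_i(V,\partial V;\Lambda)$ with the conjugate of $\operatorname{Ext}^1_\Lambda(H_{3-i}(V;\Lambda),\Lambda)$, whose dimension over $\KK$ is that of $H_{3-i}(V;\Lambda)$. Thus the dimensions in the sequence are symmetric about $H_1(F)$. Taking alternating sums on both sides, we find that the kernel and the image of $H_1(F)\to H_1(X)$ have the same dimension. We conclude by (A2).
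\end{proof}

\begin{lemma} \label{lem:nonzero}
The classes $[F_\pm]\in H_2(\Gamma;\QQ)$ and $[M_\pm]\in H_3(\Pi;\QQ)$ are non-zero.
\end{lemma}

\begin{proof}
Let $E\subset H^1(F_-;\QQ)$ and $E'\subset H^1(X;\QQ)=H^1(\Gamma;\QQ)$ be the generalized eigenspaces of $t$ for the eigenvalue $1$. The restriction $E'\to E$ is an isomorphism, since $t-1$ is invertible on $H^*(X,F_-;\QQ)$. We have $E\neq0$ because $b_1(M_-)\geq2$. The cup product form of $F_-$ is $t$-invariant and non-degenerate, so that it is non-degenerate on $E$.

Choose a symplectic basis $(a_1,b_1,\dots,a_r,b_r)$ of $E'\simeq E$. The bivector $\sum_i a_i\wedge b_i$ is $t$-invariant. Hence so is $\Theta:=\sum_i a_i\cup b_i\in H^2(\Gamma;\QQ)$, and $\langle\Theta,[F_-]\rangle=r\neq0$. By the Wang sequence, $\Theta$ extends to a class $\widetilde\Theta\in H^2(\Pi;\QQ)$, and $\langle\varphi\cup\widetilde\Theta,[M_-]\rangle=\pm r$. The same argument applies to the other end.
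\end{proof}

\subsection{Coherent functions}

A continuous function $u\colon\Omega\to\CC$ is \emph{coherent} if its weak differential $du$ is square-integrable on $\Omega$ and
$$
\sum_{g\in\Gamma}\big(\diam u(gK)\big)^2<\infty\qquad\hbox{for every compact set }K\subset\Omega.
$$
The set $K$ may meet several discs, so that this condition compares the values of $u$ on different discs. Coherent functions form a vector space $\cA$ which contains the constants and the smooth functions with compact support. It is stable under complex conjugation, under composition with Lipschitz maps $\CC\to\CC$, and under the action of $\Pi$.

Let $L^2(\Omega)$ denote the Hilbert space of square-integrable $1$-forms on $\Omega$, and define
$$
\cL:=\hbox{the closure of }\{du: u\in\cA\}\hbox{ in }L^2(\Omega).
$$
This is a $\Pi$-invariant space of closed forms. It contains the closure $\cE$ of $d\,C_c^\infty(\Omega)$. Since the hyperbolic metric is complete, $\cE$ contains $dv$ whenever $v$ and $dv$ are square-integrable.

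Fix a smooth triangulation of $F$ with ordered vertices, and lift it to $\Omega$. For a function $u$, let $\delta u$ be the simplicial coboundary of its values at the vertices, and let $u^\flat$ be the piecewise affine function with these values. The Whitney map $\Wh\colon\delta u\mapsto du^\flat$ is a bounded map from $\ell^2$-cocycles to closed square-integrable forms, which induces an isomorphism in reduced cohomology \cite{Do77}. On each triangle, $|u-u^\flat|$ and $|du^\flat|$ are bounded by a constant times the oscillation of $u$. Therefore
\begin{equation} \label{eq:flat}
du-du^\flat\in\cE
\end{equation}
as soon as $du\in L^2(\Omega)$ and the oscillations of $u$ on the triangles are square-summable. In particular, \eqref{eq:flat} holds for $u\in\cA$.

\begin{lemma} \label{lem:integral}
Let $G$ be a subgroup of $\Gamma$ and let $u,v\in\cA$. There is a class $c\in H^2(G;\CC)$ such that
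$$
\int_{\Omega'}du\wedge dv=\big\langle c,[\Omega'/G]\big\rangle
$$
for every $G$-invariant union of discs $\Omega'$ with $\Omega'/G$ compact.
\end{lemma}

\begin{proof}
For three points $x_0,x_1,x_2\in\Omega$, set
$$
a(x_0,x_1,x_2):=\frac12\det\begin{pmatrix}u(x_1)-u(x_0)&u(x_2)-u(x_0)\\ v(x_1)-v(x_0)&v(x_2)-v(x_0)\end{pmatrix}.
$$
This is the coboundary of $\frac12\big(u(x_0)v(x_1)-u(x_1)v(x_0)\big)$. The series $\sum_{g\in G}a(gx_0,gx_1,gx_2)$ converges absolutely by the Cauchy--Schwarz inequality. It defines an invariant $2$-cocycle on the free $G$-set $\Omega$, hence a class $c\in H^2(G;\CC)$. By \eqref{eq:flat}, the integral does not change if we replace $u,v$ by $u^\flat,v^\flat$. It is then the sum of $a$ over the oriented triangles of $\Omega'$, which is $\langle c,[\Omega'/G]\rangle$.
\end{proof}

Let $F'$ be a union of components of $F$, with preimage $\Omega'$. Choose lifts $e_1,\dots,e_k$ of the edges of $F'$. We identify an $\ell^2$-cochain $y$ of degree one on $\Omega'$ with the vector
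\begin{equation} \label{eq:coordinates}
\Big(\sum_{g\in\Gamma}y(g^{-1}e_j)\,g\Big)_{1\le j\le k}\in\ell^2(\Gamma)^k.
\end{equation}
The deck transformations then act by right multiplication. Let $Y\subset\ell^2(\Gamma)^k$ be the closure of $\{\delta u|_{\Omega'}:u\in\cA\}$. By \eqref{eq:flat},
\begin{equation} \label{eq:Y}
Y=\Wh^{-1}\big(\hbox{closure of }\cL|_{\Omega'}\big).
\end{equation}

\begin{lemma} \label{lem:rational}
The orthogonal projection onto $Y$ is the left multiplication by a matrix over $\cD(\Gamma)$. The von Neumann dimension of the image of $Y$ in reduced cohomology is the rank of $H_1(F';\cD(\Gamma))\to H_1(\Gamma;\cD(\Gamma))$.
\end{lemma}

\begin{proof}
Write $\cD,\cN,\cU,\ell^2$ for $\cD(\Gamma),\cN(\Gamma),\cU(\Gamma),\ell^2(\Gamma)$. The tuples of vertices of $\Omega$ are the simplices of a countable contractible free $\Gamma$-complex containing $\Omega$. For a left $\Gamma$-module $J$, let $Y_J\subset J^k$ be the set of restrictions to $\Omega'$ of the equivariant $J$-valued $1$-cocycles of this complex. For $J=\ell^2$, such a cocycle is the coboundary of a function on the vertices whose piecewise affine extension is coherent. So $Y$ is the closure of $Y_{\ell^2}$.

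If $J$ is a left $\cD$-vector space, then $Y_J$ consists of the cochains that vanish on those $1$-cycles of $F'$ over $\cD$ which die in $H_1(\Gamma;\cD)$. Hence $Y_\cU=Y_\cD\cdot\cU$. Let the columns of a matrix $A$ form a basis of $Y_\cD$, and set $Q:=A(A^*A)^{-1}A^*$. This is an orthogonal projection with entries in $\cD\cap\cN$, and $Y_\cU=Q\,\cU^k$. It follows that $Y\subset Q(\ell^2)^k$.

Conversely, the columns of $Q$ extend to $\cD$-valued cocycles, which take countably many values. There are projections $p\in\cN$, of trace arbitrarily close to $1$, such that all these values become bounded after right multiplication by $p$. Then $Qpb\in Y_{\ell^2}$ for all $b\in\cN^k$. These vectors are dense in $Q(\ell^2)^k$, so that $Y=Q(\ell^2)^k$.

By (D1), the von Neumann dimension of $Y$ is $\dim_\cD Y_\cD$. Subtracting the rank of the coboundary map of $F'$ in degree zero gives the second statement.
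\end{proof}

Let $*$ be the Hodge star on $1$-forms, so that $*dz=-i\,dz$ and $*d\bar z=i\,d\bar z$.

\begin{proposition} \label{prop:Lagrangian}
We have $\int_\Omega\alpha\wedge\beta=0$ for all $\alpha,\beta\in\cL$, and there is an orthogonal decomposition
$$
L^2(\Omega)=\cL\oplus*\cL.
$$
\end{proposition}

\begin{proof}
The first statement follows from Lemma~\ref{lem:integral} with $G=\Gamma$, since $[F]=0$. As $\cL$ is stable under conjugation, it implies that $\cL$ is orthogonal to $*\cL$. Recall the decomposition $L^2(\Omega)=\cE\oplus*\cE\oplus\cH$, where $\cH$ is the space of harmonic forms. We have $\cL=\cE\oplus L$ with $L:=\cL\cap\cH$. By Lemmas~\ref{lem:half} and~\ref{lem:rational}, the von Neumann dimension of $L$ is half that of $\cH$, which is finite. Hence $\cH=L\oplus*L$.
\end{proof}


\section{Uniformization of the Lagrangian} \label{sec:uniformization}

In this section, we use $\cL$ to glue the discs of $\Omega$ into Riemann spheres.

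\subsection{Koebe maps}

A \emph{Koebe map} is an injective holomorphic map $h\colon\Omega'\to\Sph$, defined on a non-empty union of discs, such that
\begin{itemize}
\item the complement of $h(\Omega')$ has measure zero;
\item for every smooth function $f$ on $\Sph$, the form $h^*df$, extended by zero, belongs to $\cL$.
\end{itemize}

\begin{proposition} \label{prop:Koebe}
\begin{itemize}
\item[(i)] Every disc is contained in the domain of a Koebe map.
\item[(ii)] If the domains of two Koebe maps meet, then they are equal, and the two maps differ by a M\"obius transformation.
\item[(iii)] For any Koebe map $h$ and any $\tau\in\Pi$, there is a quasiconformal homeomorphism $w$ of $\Sph$ such that $w\circ h\circ\tau^{-1}$ is a Koebe map.
\end{itemize}
\end{proposition}

\begin{proof}
Let $a$ be a point of a disc $\Delta_a$, and let $z$ be a local coordinate centered at $a$. Set $\sigma:=\chi/z$, where $\chi$ is a cutoff function equal to $1$ near $a$. We first claim that there is a unique form $\theta$ of type $(1,0)$ on $\Omega\setminus\{a\}$ such that
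\begin{equation} \label{eq:dipole}
\theta-d\sigma\in\cL.
\end{equation}
Indeed, $\bar\partial\sigma$ is smooth with compact support, so we can write $\bar\partial\sigma=\alpha+*\beta$ with $\alpha,\beta\in\cL$. The $(0,1)$-part of $\kappa:=-(\alpha+i\beta)\in\cL$ is $-\bar\partial\sigma$, and we take $\theta:=d\sigma+\kappa$. Uniqueness holds because a form of type $(1,0)$ in $\cL$ also lies in $*\cL$. Being closed and of type $(1,0)$, the form $\theta$ is holomorphic on $\Omega\setminus\{a\}$. For the same reason, $\kappa$ is holomorphic near $a$.

(i) Choose $u_n\in\cA$ with $du_n\to\kappa$. After adding a constant to $u_n$, the Poincar\'e inequality lets us assume that $u_n$ converges in $W^{1,2}_{\mathrm{loc}}(\Delta_a)$ to a primitive $u$ of $\kappa$. Replacing $u_n$ by $u_n+\chi\,(u-u_n)$, we can also assume that $u_n=u$ on a fixed neighborhood $U$ of $a$. Take $U$ so small that $\sigma+u$ is meromorphic and injective on it. Set
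$$
h_n:=\sigma+u_n\colon\Omega\longrightarrow\Sph.
$$
On each disc $\Delta$, there are constants $c_n(\Delta)$ such that $u_n-c_n(\Delta)$ converges locally in $L^2$ to a primitive of $\kappa$. Pass to a subsequence along which, for every $\Delta$, this convergence holds almost everywhere and $c_n(\Delta)$ converges in $\Sph$. Then $h_n$ converges almost everywhere to a map $h$. On each disc, $h$ is either a meromorphic primitive of $\theta$ or the constant $\infty$. Let $\Omega'\supset\Delta_a$ be the union of the discs on which $h$ is not constant.

Let $f$ be a smooth function on $\Sph$, and denote by $\zeta$ the coordinate of $\CC$. The derivatives $f_\zeta,f_{\bar\zeta}$ extend continuously by zero at $\infty$. In particular $f$ is Lipschitz on $\CC$, and since $f\circ h_n$ is smooth on $U$, we have $f\circ h_n\in\cA$. Outside $U$,
$$
d(f\circ h_n)=f_\zeta(h_n)\,dh_n+f_{\bar\zeta}(h_n)\,d\bar h_n
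$$
converges in $L^2$ to $f_\zeta(h)\,\theta+f_{\bar\zeta}(h)\,\bar\theta$ by dominated convergence. This limit is $h^*df$ on $\Omega'$ and zero elsewhere. On $U$ the sequence is constant. Therefore $h^*df\in\cL$.

Proposition~\ref{prop:Lagrangian} now gives $\int_{\Omega'}h^*(df\wedge df')=0$ for all smooth $f,f'$. Let $N(\zeta)$ be the number of preimages of $\zeta$ in $\Omega'$. We have
\begin{equation} \label{eq:area}
\int_{\Omega'\setminus U}|dh|^2<\infty,
\end{equation}
so that $N$ is integrable on $\Sph$. Every exact $2$-form on $\Sph$ is a finite sum of forms $df\wedge df'$. Thus $N$ annihilates the exact $2$-forms, and it is constant almost everywhere. The set $h(U)$ is a neighborhood of $\infty$, of infinite Euclidean area, and it is covered $N-1$ times by $\Omega'\setminus U$. So \eqref{eq:area} forces $N=1$ almost everywhere. As $h$ is open on $\Omega'$, it is injective there, and it is a Koebe map.

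(ii) Let $h$ be a Koebe map whose domain contains $a$. Compose it with a M\"obius transformation so that its principal part at $a$ is $1/z$. Let $f(\zeta):=(1-\chi_\infty(\zeta))\,\zeta$, where $\chi_\infty$ is a cutoff function with small support, equal to $1$ near $\infty$. By injectivity, $h-f\circ h-\sigma$ is smooth with compact support. Hence $dh$, extended by zero, satisfies \eqref{eq:dipole} and equals $\theta$.

Consequently, the domain of $h$ is the union of the discs on which $\theta\neq0$. Two Koebe maps $h,h'$ defined at $a$ thus have the same domain, and the above applies at every point of it. In other words, the M\"obius-invariant bidifferential
$$
\frac{dh(x)\,dh(y)}{(h(x)-h(y))^2}
$$
is the same for $h$ and $h'$. Normalize both maps at $a$ as above, so that $h'-h$ is a constant $c(\Delta)$ on each disc $\Delta$, with $c(\Delta_a)=0$. Comparing the bidifferentials for $x\in\Delta$ and $y\in\Delta_a$ gives $c(\Delta)=0$.

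(iii) The Beltrami coefficient of $\tau\circ h^{-1}$ is defined almost everywhere on $\Sph$, and its essential supremum is less than $1$. Let $w$ be a quasiconformal homeomorphism with this coefficient \cite{AB60}. Then $w\circ h\circ\tau^{-1}$ is holomorphic and injective, and its image has full measure. For $f$ smooth, $d(f\circ w)$ is an $L^2$-limit of differentials of smooth functions. Since $h^*$ is an isometry on square-integrable $1$-forms, we get $h^*d(f\circ w)\in\cL$. Finally, $\tau$ preserves $\cL$.
\end{proof}

The domains of the Koebe maps will be called \emph{clusters}. They form a $\Pi$-invariant partition of $\Omega$. If $\tau\in\Pi$ preserves the domain of $h$, there is a unique quasiconformal homeomorphism $w_\tau$ of $\Sph$ such that
\begin{equation} \label{eq:w}
w_\tau\circ h=h\circ\tau.
\end{equation}
It is a M\"obius transformation if $\tau\in\Gamma$. In particular, the stabilizer $S\subset\Gamma$ of a disc $\Delta$ acts on $\Sph$ as a Kleinian group. It acts freely, properly and cocompactly on $h(\Delta)$.

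\subsection{Clusters are not degenerate}

So far, a cluster could consist of one disc, with $S$ acting as a degenerate Kleinian group. We exclude this by comparing two estimates for what crosses a geodesic: it is finite-dimensional by Lemma~\ref{lem:rational}, and infinite-dimensional on the Riemann sphere.

\begin{proposition} \label{prop:nondegenerate}
Every cluster contains at least two discs.
\end{proposition}

\begin{proof}
Suppose that $h\colon\Delta\to\Sph$ is a Koebe map defined on a single disc, with stabilizer $S\subset\Gamma$. Let $\cM\subset\cL$ be the closure of the space of the forms $h^*df$. The Hodge decomposition of the sphere gives $L^2(\Delta)=\cM\oplus*\cM$. Since $\cL$ is orthogonal to $*\cM$, we have $\cL|_\Delta=\cM$.

Apply Lemma~\ref{lem:rational} to $F':=\Delta/S$, choosing the edges $e_j$ in $\Delta$. The $\ell^2$-cochains of $\Delta$ are then identified with $\ell^2(S)^k$. By \eqref{eq:Y}, the space $Y$ is the orthogonal sum of the translates of
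$$
Y_0:=\Wh^{-1}(\cM)\subset\ell^2(S)^k.
$$
So the projection $Q$ onto $Y$ is induced from the projection onto $Y_0$, and its entries lie in $\cN(S)$. By Lemmas~\ref{lem:rational} and~\ref{lem:descent}, they lie in $\cD(S)$. Any matrix over $\cD(S)$ has a linear representation \cite[Chapter 4]{Co95}: we can write $Q=A_1A_2^{-1}A_3$, where the $A_i$ are matrices over $\CC[S]$ and $A_2$ is invertible over $\cD(S)$. Let $\cZ$ be the Hilbert space of the pairs $(v,v')$ of vectors over $\ell^2(S)$ such that $A_2v=A_3v'$. For such a pair, $A_1v=Qv'$. The vectors $v'$ that occur are dense, because $A_2^{-1}A_3$ is densely defined. Thus we have a bounded $S$-equivariant map with dense image
$$
C\colon\cZ\longrightarrow Y_0,\qquad (v,v')\longmapsto A_1v.
$$

Choose $\gamma\in S$ such that $w_\gamma$ is loxodromic. Its axis $\ell\subset\Delta$ separates $\Delta$ into half-planes $\Delta^+$ and $\Delta^-$. In accordance with \eqref{eq:coordinates}, place each $s\in S$ at the point $s^{-1}x_0$, for a fixed $x_0\in\Delta$. Matrices over $\CC[S]$ then move supports by a bounded distance. Let $\cZ_0\subset\cZ$ consist of the pairs that vanish within distance $r$ of $\ell$, where $r$ is large and fixed. This is the kernel of a bounded $\gamma$-equivariant map $\cZ\to\ell^2(\ZZ)^{k_0}$ for some integer $k_0$. For $z\in\cZ_0$, the part $z^+$ of $z$ located in $\Delta^+$ still belongs to $\cZ$, and the product of $\Wh(Cz)$ by the indicator function of $\Delta^+$ is $\Wh(Cz^+)\in\cM$. By Proposition~\ref{prop:Lagrangian},
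\begin{equation} \label{eq:cut}
\int_{\Delta^+}\Wh(Cz)\wedge\eta=0\qquad\hbox{for all }z\in\cZ_0,\ \eta\in\cM.
\end{equation}

Now consider the torus $T$ obtained from $\Sph$ by removing the fixed points of $w_\gamma$ and dividing by $w_\gamma$. The image of $h(\ell)$ is an essential simple closed curve $c$, so that $T\setminus c$ is connected. The images $T^\pm$ of $h(\Delta^\pm)$ are disjoint non-empty open subsets of $T\setminus c$. Say that a point of $T\setminus c$ is \emph{singular} if it has no neighborhood on which the indicator function of $T^+$ is constant almost everywhere. There are infinitely many singular points, since a finite set does not disconnect $T\setminus c$. None of them lies in the image of $h(\Delta)$.

Take $m>k_0$ singular points, and disjoint small coordinate neighborhoods $U_1,\dots,U_m$ of them. The triangles meeting $\ell$ have compact image in $T$, and we choose the $U_i$ disjoint from it. Lift each $U_i$ to $\Sph$. The indicator function of $h(\Delta^+)$ has a non-zero weak derivative on $U_i$. So there are smooth functions $f_i,f_i'$ supported in $U_i$ with
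$$
\int_{h(\Delta^+)}df_i\wedge df'_i=1.
$$
Set $u_i:=f_i\circ h$ and $\eta_i:=h^*df'_i$. The forms $\gamma^n\eta_j$ have pairwise disjoint supports and bounded norms. Hence
$$
\Phi\colon Y_0\longrightarrow\ell^2(\ZZ)^m,\qquad y\longmapsto\Big(\int_{\Delta^+}\Wh(y)\wedge\gamma^n\eta_j\Big)_{n\in\ZZ,\,1\le j\le m}
$$
is bounded and $\gamma$-equivariant.

We claim that $\Phi$ has dense image. Normalize $h$ so that it has a pole. Outside a neighborhood of the pole, $h$ is bounded and injective, so that $dh$ is square-integrable there. By the mean value inequality, the spherical diameters of the images of the triangles are square-summable, and so are the oscillations of $u_i$. Thus $v_i:=u_i-u_i^\flat$ and $dv_i$ are square-integrable, and $\delta u_i\in Y_0$. Moreover $v_i$ vanishes near $\ell$, so the restriction of $dv_i$ to $\Delta^+$ belongs to $\cE$. Therefore we may replace $\Wh(\delta u_i)$ by $du_i$ in the integrals that define $\Phi(\delta u_i)$. We find that $\Phi(\delta u_i)$ is the $i$-th standard generator of $\ell^2(\ZZ)^m$, which proves the claim.

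So $\Phi\circ C$ has dense image, and it vanishes on $\cZ_0$ by \eqref{eq:cut}. The orthogonal complement of $\cZ_0$ in $\cZ$ has von Neumann dimension at most $k_0$ over $\langle\gamma\rangle$. This gives $m\leq k_0$, a contradiction.
\end{proof}


\section{Rigidity of fibered cobordisms} \label{sec:fibered}

We can now identify the clusters, using the dynamics of the monodromy.

\begin{theorem} \label{th:fibered}
In a fibered cobordism, the subgroups $\pi_-$ and $\pi_+$ are conjugate in $\Pi$. Moreover, the fiber group $\pi_-\cap\Gamma$ fixes exactly one point of $\Pi/\pi_+$.
\end{theorem}

\subsection{Review of two classical results}

Let $S$ be a Kleinian group, isomorphic to the group of a closed surface of genus at least $2$, whose domain of discontinuity has a simply connected invariant component $D$. By Maskit \cite{Ma70}, $S$ has finitely many conjugacy classes of maximal parabolic subgroups. If it has no parabolic element, then one of the following holds. Either $D$ is the whole domain of discontinuity, and so is dense in $\Sph$. Or $S$ is quasi-Fuchsian: then $D^*:=\Sph\setminus\overline D$ is a Jordan domain and $D^*/S$ is a closed surface.

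Next, let $w$ be a quasiconformal self-homeomorphism of a closed Riemann surface, homotopic to a pseudo-Anosov map with stretch factor $\lambda$. By Bers \cite{Be78}, its maximal dilatation is at least $\lambda^2$. If equality holds, then $w$ is extremal in its homotopy class. By Teichm\"uller's uniqueness theorem, its Beltrami coefficient is then $k\,\bar\psi/|\psi|$ for a constant $k>0$ and a non-zero holomorphic quadratic differential $\psi$.

\subsection{Proof of Theorem~\ref{th:fibered}}

An element $\tau\in\Pi$ with $\varphi(\tau)=d_-d_+$ preserves each component of $F_\pm$, and acts on it as a pseudo-Anosov map with a stretch factor $\lambda_\pm$. We will prove the following statement, which implies the theorem:
\begin{itemize}
\item[$(\star)$] each cluster consists of one negative and one positive disc, and these are the only discs preserved by their common stabilizer in $\Gamma$.
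\end{itemize}
Since $(\star)$ is symmetric in the two ends, we may assume that $\lambda_-\geq\lambda_+$.

Let $\Delta$ be a negative disc with stabilizer $S\subset\Gamma$, and let $h$ be a Koebe map defined on its cluster. Choose $\tau$ as above with $\tau\Delta=\Delta$. By \eqref{eq:w}, the homeomorphism $w:=w_\tau$ has maximal dilatation at most $\lambda_-^2$, and it conjugates $w_s$ to $w_{\tau s\tau^{-1}}$ for every $s\in S$.

The set $D:=h(\Delta)$ is a component of the domain of discontinuity of $S$, because $D/S$ is compact. Conjugation by $w$ permutes the finitely many conjugacy classes of maximal parabolic subgroups. A pseudo-Anosov map has no periodic non-trivial conjugacy class, so there is no parabolic element. By Proposition~\ref{prop:nondegenerate}, the cluster contains another disc $\Delta'$, and $h(\Delta')$ is an open set disjoint from $D$. Hence $S$ is quasi-Fuchsian and $h(\Delta')\subset D^*$.

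The map $w$ descends to $D^*/S$, where it induces the same outer automorphism of $S$ as on $D/S$. So it is homotopic to a pseudo-Anosov map with stretch factor $\lambda_-$, and it is extremal. Its Beltrami coefficient on $D^*$ is therefore $k\,\bar\psi/|\psi|$, with $\psi$ holomorphic on $D^*$. On the other hand, $\tau$ is affine for the flat structure of $\Omega$. So the Beltrami coefficient of $w$ on $h(\Delta')$ is $k'\,\bar\psi'/|\psi'|$, where $k'>0$ and $\pm\psi'$ is the image under $h$ of the quadratic differential of $\Delta'$. The meromorphic function $\psi/\psi'$ is then positive almost everywhere, hence constant.

The flat metric $|\psi'|$ on $h(\Delta')$ is complete, since it is lifted from a closed surface. Thus $h(\Delta')$ is complete for the length metric of $|\psi|$. Any point of $D^*$ can be joined to $h(\Delta')$ by a path of finite $|\psi|$-length, and by completeness such a path cannot leave $h(\Delta')$. We conclude that $h(\Delta')=D^*$. So the cluster is $\Delta\sqcup\Delta'$, and the two discs have the same stabilizer in $\Pi$.

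Let $\Delta''$ be any disc preserved by $S$. The surface $\Delta''/S$ is homotopy equivalent to $\Delta/S$. So it is closed, and $[\Delta''/S]=\varepsilon\,[\Delta/S]$ in $H_2(S;\ZZ)$ with $\varepsilon=\pm1$. Lemma~\ref{lem:integral} and continuity give
$$
\int_{\Delta''}\alpha\wedge\beta=\varepsilon\int_\Delta\alpha\wedge\beta\qquad\hbox{for all }\alpha,\beta\in\cL.
$$
Take $\alpha=h^*df$ and $\beta=h^*df'$ with $\int_Ddf\wedge df'\neq0$. These forms are supported in $\Delta\sqcup\Delta'$, and the integral of $\alpha\wedge\beta$ over $\Delta\sqcup\Delta'$ is zero. Therefore $\Delta''$ is $\Delta$ or $\Delta'$, and $[\Delta'/S]=-[\Delta/S]$.

Suppose that $\Delta'$ is negative. Since $\Pi$ is transitive on the negative discs, the clusters define an involution of the set of negative discs. It descends to an involution of the set of components of $F_-$ which changes the sign of their classes in $H_2(\Gamma;\QQ)$. Then $[F_-]=0$, contrary to Lemma~\ref{lem:nonzero}. So $\Delta'$ is positive. As $\Pi$ is also transitive on the positive discs, $(\star)$ follows. \qed


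\section{Rigidity of special manifolds} \label{sec:proofs}

It remains to reduce the theorems of the introduction to the fibered case.

\subsection{Review of RFR\texorpdfstring{$p$}{p} groups}

Fix a prime $p$. For a finitely generated group $G$, define characteristic subgroups of finite index by $G_0:=G$ and
$$
G_{n+1}:=\ker\Big(G_n\longrightarrow\big(H_1(G_n;\ZZ)/\Tors\big)\otimes\ZZ/p\Big).
$$
The group $G$ is \emph{RFR$p$} if $\bigcap_nG_n=\{1\}$. Finitely generated subgroups of right-angled Artin groups are RFR$p$ for every $p$ \cite{KS20}.

Let $M$ be a closed hyperbolic $3$-manifold whose group $\pi$ is RFR$p$, and let $M_n$ be the cover with group $\pi_n$. These covers form a RFRS tower in the sense of Agol. We use his theorem \cite[Theorem 5.1]{Ag08} in the following form: \emph{for any non-zero $\xi\in H^1(M;\QQ)$, the pull-back of $\xi$ to $M_n$ lies in the closure of a fibered cone, for all large $n$.} (The cover produced by Agol's proof is a term of the given tower; see also \cite{AS23}.) Note that $b_1(M)\geq1$, and that $b_1(M_n)\geq2$ for large $n$. Otherwise, the non-trivial kernel of $\pi\to H_1(\pi;\QQ)$ would be contained in every $\pi_n$.

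\subsection{The conjugacy theorem}

\begin{theorem} \label{th:main}
Let $M$ be a closed hyperbolic $3$-manifold whose group $\pi$ is RFR$p$. Let $W$ be a $\ZZ/p$ homology cobordism from $M$ to a closed $3$-manifold $M'$ with group $\pi'$. Set $P:=\pi_1(W)$ and $\Pi:=P/P^{(\omega)}$, and let $B\subset\Pi$ be the image of $\pi'$. Then $\pi$ injects in $\Pi$ and fixes exactly one point of $\Pi/B$. In particular, $\pi$ is conjugate to a subgroup of $B$. Moreover, $[M]\neq0$ in $H_3(\Pi;\QQ)$.
\end{theorem}

\begin{proof}
We first extend the tower over $W$. The groups $H_*(W,M;\ZZ)$ and $H_*(W,M';\ZZ)$ are finite of order prime to $p$. So the inclusions induce isomorphisms $\pi/\pi_1\simeq P/P_1\simeq\pi'/\pi'_1$, where the indices refer to the above series. The cover $W_1$ of $W$ with group $P_1$ is thus a cobordism between the connected covers $M_1$ and $M'_1$. It is again a $\ZZ/p$ homology cobordism, since $(\ZZ/p)[P/P_1]$ has a finite filtration with trivial quotient modules. By induction, the cover $W_n$ with group $P_n$ is a $\ZZ/p$ homology cobordism from $M_n$ to $M'_n$, and $\pi/\pi_n\simeq P/P_n\simeq\pi'/\pi'_n$.

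We have $P^{(n)}\subset P_n$. Hence $\pi$ injects in $\Pi$, and $(P_n)^{(\omega)}=P^{(\omega)}$. Set $\Pi_n:=P_n/P^{(\omega)}$ and let $B_n$ be the image of $\pi'_n$. Then $B_n=B\cap\Pi_n$ and $\Pi_nB=\Pi$, so that
\begin{equation} \label{eq:cosets}
\Pi/B=\Pi_n/B_n.
\end{equation}

Choose $n$ such that $M_n$ fibers and $b_1(M_n)\geq2$. Let $\varphi\colon\Pi_n\to\ZZ$ be any epimorphism whose restriction to $M_n$ is a fibered class. The monodromy is pseudo-Anosov since $M_n$ is hyperbolic. By Lemma~\ref{lem:double}, the double of $W_n$ along $M_n'$ is a fibered cobordism, with quotient group
$$
G:=\Pi_n*_{B_n}\overline\Pi_n.
$$
Write $g\mapsto\bar g$ for the identification $\Pi_n\to\overline\Pi_n$, which is the identity on $B_n$. The groups of the two ends are $\pi_n$ and $\overline\pi_n$. Let $S:=\pi_n\cap\ker\varphi$.

By Theorem~\ref{th:fibered}, $S$ fixes exactly one point of $G/\overline\pi_n$. So it fixes a vertex of type $\overline\Pi_n$ in the Bass--Serre tree of $G$. It also fixes the vertex $\Pi_n$, hence an edge at this vertex. This edge is a point $gB_n$ of $\Pi_n/B_n$.

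Let $gB_n$ be any point of $\Pi_n/B_n$ fixed by $S$. For $s\in S$ we have $g^{-1}sg\in B_n$, so that $g^{-1}sg=\bar g^{-1}\bar s\bar g$. Thus $S$ fixes the point $g\bar g^{-1}\overline\pi_n$ of $G/\overline\pi_n$. By uniqueness, the coset $g\bar g^{-1}\overline\Pi_n=g\overline\Pi_n$ does not depend on the chosen fixed point. Since $\Pi_n\cap\overline\Pi_n=B_n$, neither does $gB_n$.

By \eqref{eq:cosets}, $S$ has a unique fixed point in $\Pi/B$. As $S$ is normal in $\pi_n$, this is the unique fixed point of $\pi_n$. As $\pi_n$ is normal in $\pi$, it is the unique fixed point of $\pi$.

Finally, $[M_n]$ is non-zero in $H_3(G;\QQ)$ by Lemma~\ref{lem:nonzero}, hence in $H_3(\Pi_n;\QQ)$. It is the transfer of $[M]\in H_3(\Pi;\QQ)$, so $[M]\neq0$.
\end{proof}

\begin{corollary} \label{cor:norm}
Under the assumptions of Theorem~\ref{th:main}, we have $x_M(\xi|_M)\leq x_{M'}(\xi|_{M'})$ for all $\xi\in H^1(W;\RR)$.
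\end{corollary}

\begin{proof}
Let $n$ and $\varphi$ be as in the previous proof. Let $F_-$ be the fiber of $\varphi$ in $M_n$, with $d$ components. Let $X'$ be the infinite cyclic cover of $M'_n$ defined by $\varphi$, with $d'$ components. Since $\pi_n$ is conjugate into $B_n$, the integer $d'$ divides $d$. Note that $b_1(X')$ is finite, by the argument of Lemma~\ref{lem:half} applied to $W_n$.

By Theorem~\ref{th:fibered}, $H_1(F_-;\QQ)$ and $H_1(F_+;\QQ)$ have the same image in $H_1(\ker\varphi|_G;\QQ)$. By Lemma~\ref{lem:half}, this image has dimension $b_1(F_-)$. Therefore $H_1(F_-;\QQ)$ injects in $H_1(\ker\varphi|_{\Pi_n};\QQ)$. Its image there is the $\QQ[t^{\pm1}]$-submodule generated by $H_1(S;\QQ)$. As $S$ is conjugate into $B_n$, it is contained in the image of $H_1(X';\QQ)$. Thus $b_1(X')\geq b_1(F_-)$.

A primitive class on a closed $3$-manifold, whose infinite cyclic cover has finite first Betti number $b$, has Thurston norm at least $b-2$ \cite[Proposition 6.1]{Mc02}. Applying this to $\varphi/d'$, we get
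$$
x_{M'_n}(\varphi)\ \geq\ b_1(X')-2d'\ \geq\ b_1(F_-)-2d\ =\ x_{M_n}(\varphi).
$$
By homogeneity and continuity, this inequality holds on the closure of every fibered cone of $M_n$. Let $\xi\neq0$ be rational, and choose $n$ large so that its pull-back $\xi_n$ lies in such a closure. Let $N$ be the degree of the cover. The Thurston norm of $M$ is multiplicative under finite covers \cite[Corollary 6.13]{Ga83}, and surfaces in $M'$ can be lifted to $M'_n$. So
$$
N\,x_M(\xi)=x_{M_n}(\xi_n)\leq x_{M_n'}(\xi_n)\leq N\,x_{M'}(\xi).
$$
The general case follows by continuity.
\end{proof}

\subsection{Proofs of Theorems I and II}

Let $M$ be special and hyperbolic, and let $W$ be a rational homology cobordism from $M$ to $M'$. Then $W$ is a $\ZZ/p$ homology cobordism for all large primes $p$, and $\pi$ is RFR$p$. So Theorem~\ref{th:main} and Corollary~\ref{cor:norm} apply. After changing the base paths, we may assume that $\pi\subset B$ in $\Pi$.

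For a group $G$, let $G^\natural$ be its quotient by the intersection of its rational lower central series. This is its largest residually torsion-free nilpotent quotient. The projection $P\to P^\natural$ factors through $\Pi$. By the rational version of Stallings' theorem \cite[Theorem 7.3]{St65}, both $\pi=\pi^\natural$ and $(\pi')^\natural$ inject in $P^\natural$. Hence the inclusion $\pi\subset B$ gives an embedding of $\pi$ in $(\pi')^\natural$. Together with Corollary~\ref{cor:norm}, this proves Theorem~II.

Assume now that $\pi'$ is residually torsion-free nilpotent. Then $\pi'$ injects in $\Pi$, so that $\pi\subset\pi'$. The group $\pi$ is freely indecomposable and not cyclic. By Kurosh's theorem, we can write $M'=N\,\sharp\,N'$ with $N$ prime and $\pi$ conjugate into $\pi_1(N)$. The map $H_1(\pi;\QQ)\to H_1(\pi';\QQ)$ is an isomorphism, since both groups map isomorphically to $H_1(\Pi;\QQ)=H_1(W;\QQ)$. Thus $b_1(N')=0$. As $\pi_1(N')$ is residually torsion-free nilpotent, it is trivial, and $N'=S^3$ by the Poincar\'e conjecture. So $M'=N$ is prime with infinite non-cyclic fundamental group. It is therefore irreducible and aspherical.

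The inclusion $\pi\subset\pi'$ is induced by a map $j\colon M\to M'$. In $H_3(\Pi;\QQ)$ we have $[M]=\deg(j)\,[M']$. We also have $[M]=[M']$, because of $W$, and $[M]\neq0$. Hence $\deg(j)=1$, which implies that $\pi=\pi'$. The manifold $M$ is Haken since $b_1(M)>0$. By Waldhausen's theorem \cite{Wa68}, $j$ is homotopic to a homeomorphism, and this homeomorphism preserves the orientation. It agrees with $W$ on $H_1(\,\cdot\,;\QQ)$ and $H_3(\,\cdot\,;\QQ)$ by construction, and on $H_2(\,\cdot\,;\QQ)$ by Poincar\'e duality. This proves Theorem~I. \qed

\begin{remark}
The last two paragraphs only use that $\pi'$ injects in $\Pi$: then $\pi_1(N')$ is locally indicable, so it is again trivial. This holds if $\pi'$ is RFR$p$ and $W$ is a $\ZZ/p$ homology cobordism. Hence a closed hyperbolic $3$-manifold with RFR$p$ group is the only manifold with RFR$p$ group in its $\ZZ/p$ homology cobordism class.
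\end{remark}

\begin{remark}
Our proof needs a fibered cover of $M$ that extends over $W$. We do not know whether Theorem~I holds when $\pi_1(M)$ is only assumed to be residually torsion-free nilpotent, nor whether a special hyperbolic manifold minimizes the simplicial volume in its class.
\end{remark}


\appendix

\section{Proof of Lemma~\ref{lem:descent}} \label{app}

Let $G$ be a countable locally indicable group. Let $H\subset G$ be a finitely generated subgroup, and let $\alpha\colon H\to\ZZ$ be an epimorphism with kernel $K$ and $\alpha(t)=1$. By (D2), $\cD(H)$ embeds in the skew Laurent series ring $\cD(K)((t))$. So any $x\in\cD(H)$ has an expansion $\sum_ix_i$ with \emph{homogeneous terms} $x_i\in\cD(K)\,t^i$.

Dicks, Herbera and S\'anchez \cite{DHS04} defined a complexity with values in a well-ordered set; see also \cite[Section 1.4 and the proof of Theorem 6.1]{JL20}. Up to multiplication by a group element, any $x\in\cD(G)$ is either a scalar, or lies in some $\cD(H)$ where all its homogeneous terms are less complex than $x$. This yields the following induction principle. \emph{Let $\cP\subset\cD(G)$ contain $\CC$ and be stable under left and right multiplication by $G$. Assume that, for all $(H,\alpha)$, an element of $\cD(H)$ belongs to $\cP$ whenever its homogeneous terms do. Then $\cP=\cD(G)$.}

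We apply it to the set $\cP$ of those $x\in\cD(G)$ such that
$$
x\in\cU(S)\,g\ \Longrightarrow\ x\in\cD(S)\,g\qquad\hbox{for every subgroup $S\subset G$ and every $g\in G$.}
$$
This set contains $\CC$ and is stable under multiplication by $G$. Let $x\in\cD(H)$ be non-zero, with homogeneous terms in $\cP$, and assume that $x\in\cU(S)\,g$. The bounded operator $x(1+x^*x)^{-1/2}$ determines $x$, and its Fourier coefficients are supported in $H\cap Sg$. Multiply $x$ on the right by the inverse of an element of this set, and replace $S$ by $S\cap H$. We are reduced to the case where $S\subset H$ and $x\in\cU(S)$, and we must show that $x\in\cD(S)$.

Write $x=b^{-1}a=cd^{-1}$ with $a,b,c,d\in\cD(K)[t^{\pm1}]$. Let $Z$ be a central variable. For $y\in\cD(H)$, set $y(Z):=\sum_iy_iZ^i\in\cD(H)((Z))$. This defines a ring homomorphism, so that
$$
x(Z)=b(Z)^{-1}a(Z)=c(Z)\,d(Z)^{-1}.
$$
For a complex number $z$ of modulus one, the automorphism $\theta_z$ of $\cU(H)$ given by $g\mapsto z^{\alpha(g)}g$ preserves $\cD(H)$ and $\cU(S)$. Hence
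$$
\theta_z(x)=b(z)^{-1}a(z)=c(z)\,d(z)^{-1}
$$
belongs to the division ring $E:=\cD(H)\cap\cU(S)$.

Choose a right $E$-linear map $\lambda\colon\cD(H)\to E$ with $\lambda(b)\neq0$. Let $a^\lambda(Z)$ and $b^\lambda(Z)\neq0$ be obtained by applying $\lambda$ to the coefficients of $a(Z)$ and $b(Z)$. Applying $\lambda$ to $b(z)\,\theta_z(x)=a(z)$ gives $b^\lambda(z)\,c(z)=a^\lambda(z)\,d(z)$. This holds for infinitely many $z\in\CC$, hence as an identity of Laurent polynomials. Therefore $x(Z)=b^\lambda(Z)^{-1}a^\lambda(Z)\in E((Z))$. So each $x_i$ lies in $\cU(S)$, and in fact in $\cD(S)$ since $x_i\in\cP$.

Finally, choose a right $\cD(S)$-linear map $\mu\colon\cD(H)\to\cD(S)$ with $\mu(b)\neq0$. Applying it to the coefficients of $b(Z)\,x(Z)=a(Z)$ gives $b^\mu(Z)\,x(Z)=a^\mu(Z)$, that is, $b^\mu(Z)\,c(Z)=a^\mu(Z)\,d(Z)$. Setting $Z=1$, we obtain
$$
x=cd^{-1}=\mu(b)^{-1}\mu(a)\in\cD(S).
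$$
Thus $\cP=\cD(G)$, which proves the lemma. \qed


\end{document}
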